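# Quantization of integrable systems: a polynomial counterexample and a global existence theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Is every Liouville integrable system the classical limit of a quantum integrable system? We show that the answer is no. Two explicit Poisson commuting polynomials on $\mathbb R^4$ have no commuting quantization, whatever quantum corrections are added. We then show that the answer is yes for every proper system with non-degenerate singularities, in any dimension and of any Williamson type.

## 1. Introduction

An *integrable system* on a symplectic manifold $(M^{2n},\omega)$ is a smooth map $f=(f_1,\dots,f_n):M\to\mathbb R^n$ whose components Poisson commute and are independent almost everywhere. Let $\star$ be a differential star product, so that $a\star b-b\star a=\nu\{a,b\}+O(\nu^2)$, where $\nu=\hbar/i$ and $\{\xi,x\}=1$. A *quantization* of $f$ is a family of $\star$-commuting series
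$$F_i=f_i+\nu f_{i,1}+\nu^2f_{i,2}+\cdots .$$
These are the full symbols of operators that commute modulo $O(\hbar^\infty)$.

Vũ Ngọc's normal form theorem [VN], and the spectral theory built on it, start from such a family. Whether one always exists is the question posed by Garay and van Straten [GvS]. Its operator version is Problem 7.1 of [BMMT].

**Previous results.** Quantizations exist for Lagrangian fibre bundles [RY], for toric systems [CPV], and near a single non-degenerate singular point [VN, §3.4]. The best general result is that of [GvS]: the obstructions lie in a module $H^2(f)$, and a flat polynomial system is quantizable if this module is torsion free. Garay and van Straten report that it is torsion free in all cases known to them. The obstructions were reformulated in [ST]. To my knowledge, no non-quantizable integrable system was known, and there was no global existence theorem for general non-degenerate systems.

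**Theorem A.** *The polynomials*
$$f_1=x^8(x-3y)\,\xi^3,\qquad f_2=x(x^2-xy-y^2)\,\xi+5y^3\eta$$
*form an integrable system on $T^*\mathbb R^2$. There are no $F_1,F_2\in\mathbb C[[x,y,\xi,\eta,\nu]]$ with $F_i\equiv f_i \bmod \nu$ and*
$$F_1\star F_2\equiv F_2\star F_1 \pmod{\nu^5}.$$
*Likewise, for $n>2$ the system $(f_1,f_2,\xi_3,\dots,\xi_n)$ has no lifts commuting modulo $\nu^5$.*

The obstruction is in the Taylor series at the origin. It therefore excludes polynomial, analytic and smooth corrections, self-adjoint or not, for every star product. It also excludes commuting differential operators with principal symbols $f_1,f_2$. Since $f_1,f_2$ are homogeneous and coprime, the system is flat in the sense of [GvS], so its module $H^2(f)$ has torsion.

Say that $\star$ has *trivial class* if its Deligne characteristic class is $[\omega]/\nu$. Say that $\star$ is *even* if its coefficients are real and $\nu\mapsto-\nu$ is an anti-automorphism. Every symplectic manifold has a star product of trivial class, unique up to equivalence, and Fedosov's product is an even representative [Fe, GR, Ne].

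**Theorem B.** *Let $\star$ have trivial class, and let $f$ be an integrable system whose singularities are all non-degenerate. If $f$ is proper, it has a quantization on $M$. Without properness, it has one on every relatively compact open set. If $\star$ is even, the $F_i$ can be taken to be real series in $\nu^2$.*

Here *non-degenerate* means that each point has an Eliasson normal form (§3). Hyperbolic blocks are allowed. There is no assumption on the topology of $M$ or of the fibres.

**Corollary C.** *Let $f$ be an integrable system on $M$ with non-degenerate singularities.*

1. *If $M=T^*Y$ and $K\subset M$ is compact, then near $K$ the $f_i$ are the principal symbols of self-adjoint semiclassical pseudodifferential operators that commute microlocally modulo $O(\hbar^\infty)$.*
2. *If $M$ is compact Kähler, with a prequantum bundle and a half-form bundle, then the $f_i$ are the principal symbols of self-adjoint Berezin–Toeplitz operators that commute exactly.*

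The system of Theorem A is not proper, and its zero fibre is not reduced. I do not decide whether there is a counterexample that is proper or has reduced fibres.

## 2. Proof of Theorem A

Let $\mathcal O=\mathbb C[[x,y]]$, and let $\mathcal D$ be the ring of differential operators with coefficients in $\mathcal O$. Put
$$\ell_2=x-3y,\qquad \ell_3=x+2y,\qquad w=x\ell_2\ell_3,\qquad z=\frac{\ell_2^{\,2}\,\ell_3^{\,3}}{x^5y^6},$$
$$X=w\,\partial_x+5y^2(x\partial_x+y\partial_y),\qquad U=\frac{w}{30y^2}\,\partial_x .$$
The function $z$ is homogeneous of degree $-6$, and
$$\partial_x\log z=\frac2{\ell_2}+\frac3{\ell_3}-\frac5x=\frac{30y^2}{w}.$$
Hence
$$Xz=0,\quad Uz=z,\quad Xy=5y^3,\quad Uy=0,\qquad\text{and so}\quad [X,U]=0 .$$
The symbol of $X$ is $f_2$, and the principal symbol of $z^{-1}(30U)^3$ is $f_1$. These operators commute, so $\{f_1,f_2\}=0$. The two functions are independent because only $f_2$ involves $\eta$.

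The operator $z^{-1}(30U)^3$ has poles. We show that no lower order terms can remove them.

**Lemma 1.** *If $\varphi\in\mathcal O[1/(yw)]$ and $X\varphi=0$, then $\varphi\in\mathbb C[z,z^{-1}]$. If moreover $\varphi\in\mathcal O[1/(xy)]$, then $\varphi\in\mathbb C[z]$. If moreover $w\varphi\in\mathcal O[1/y]$, then $\varphi$ is constant.*

*Proof.* Since $X$ is homogeneous, it kills each homogeneous component $\varphi_d$ of $\varphi$. Then $\varphi_d^{\,6}z^d$ is a rational function of $x/y$ killed by $X$. It is constant, because $X(x/y)=w/y\ne0$.

If $\varphi_d\neq0$, comparing orders along $x=0$ gives $6\mid d$, so $\varphi_d$ is a multiple of $z^{-d/6}$. Any homogeneous denominator of $\varphi$ is a denominator of every $\varphi_d$. All three claims follow, since $z$ has a double zero along $\ell_2=0$ and a pole of order five along $x=0$. ∎

**Lemma 2.** *Let $r\in\mathcal O$ and $L=X+r$.*

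*(a) An operator in $\mathcal D$ of order at most $1$ commuting with $L$ has the form $\alpha L+\beta$ with $\alpha,\beta\in\mathbb C$.*

*(b) No operator in $\mathcal D$ of order $3$ with principal symbol $f_1$ commutes with $L$.*

*Proof.* Let $R=\mathcal O[1/y]$. The coefficient of $\partial_y$ in $L$ is invertible in $R$. So an operator $P\in\mathcal D$ of order $k$ is uniquely $\sum_i P_iL^i$, with $P_i\in R[\partial_x]$ of order at most $k-i$. That coefficient is also independent of $x$, so $[L,R[\partial_x]]\subset R[\partial_x]$. Therefore, if $P$ commutes with $L$, so does each $P_i$.

(a) Here $P_1$ is a function killed by $X$, hence a constant $\alpha$. Write $P-\alpha L=b\,\partial_x+b_0=\varphi U+b_0$, with $b,b_0\in\mathcal O$. The first order part of the commutator with $L$ gives $X\varphi=0$. By Lemma 1, $\varphi=30y^2b/w$ is constant. Since $y$ does not divide $w$, this constant is zero. Finally $Xb_0=0$, so $b_0$ is constant.

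(b) Suppose $P$ is such an operator. Then
$$P_0=x^8\ell_2\,\partial_x^3+b_2\partial_x^2+b_1\partial_x+b_0,\qquad b_i\in R,$$
commutes with $L$, and so does $Q=30^{-3}zP_0$.

Let $R'=\mathcal O[1/(xy)]$. The coefficient of $\partial_x^k$ in $Q$ lies in $w^kR'$, and $w^k\partial_x^k$ is a polynomial of degree $k$ in $U$ over $R'$. So $Q$ is a monic cubic in $U$ over $R'$. Completing the cube,
$$Q=V^3+d_1V+d_0,\qquad V=U+\psi,\qquad \psi,d_0,d_1\in R'.$$
The commutator $[L,V]=X\psi-Ur$ is a function, and the second order part of $[L,Q]=0$ shows that it vanishes. Then $Xd_1=Xd_0=0$, so $d_0,d_1\in\mathbb C[z]$ by Lemma 1. Their values at $z=0$ define a cubic with complex coefficients,
$$\Pi(\lambda)=\lambda^3+d_1(0)\lambda+d_0(0).$$

Fix $a\in\{2,3\}$. We have $R'/\ell_aR'=\mathbb C((y))$ and $U(R')\subset\ell_aR'$. Also $U\ell_a\equiv\ell_a/a \pmod{\ell_a^2}$. Let $\psi_a\in\mathbb C((y))$ be the class of $\psi$. On $\ell_a^jR'/\ell_a^{j+1}R'$, the operator $V$ acts as multiplication by $\psi_a+j/a$. Since $z\equiv0\bmod\ell_a$, the operator $Q$ acts there as $\Pi(\psi_a+j/a)$.

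On the other hand, $Q(R')\subset zR'\subset\ell_a^{\,a}R'$. Hence
$$\Pi(\psi_a+j/a)=0\qquad(0\le j<a).$$
In particular $\psi_a\in\mathbb C$. For $a=3$, the three roots of $\Pi$ are therefore $\psi_3,\ \psi_3+\frac13,\ \psi_3+\frac23$. For $a=2$, two roots of $\Pi$ differ by $\frac12$. This is a contradiction. ∎

*Proof of Theorem A.* All star products are locally equivalent, so we may use the standard ordering $\xi\mapsto\nu\partial_x$, $\eta\mapsto\nu\partial_y$. Grade by total degree in $(\xi,\eta,\nu)$. An element of the star algebra is then a series $\sum_m\nu^mA_m$, with $A_m\in\mathcal D$ of order at most $m$. Its reduction modulo $\nu$ is the sum of the order $m$ symbols of the $A_m$.

Suppose that $F_1=\sum\nu^mA_m$ and $F_2=\sum\nu^mB_m$ are lifts commuting modulo $\nu^5$. Then:

- $A_0=B_0=0$, and $B_1=L=X+r$ for some $r\in\mathcal O$;
- $A_1$ is a function, and $A_2,B_2$ have order at most $1$;
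- $A_3$ has principal symbol $f_1$;
- $\sum_{i+j=m}[A_i,B_j]=0$ for $m\le4$.

The equation for $m=2$ says that $XA_1=0$, so $A_1$ is constant. Subtract $\nu A_1$ from $F_1$. The equation for $m=3$ and Lemma 2(a) now give $A_2=\alpha L+\beta$. Subtract $\alpha\nu F_2+\beta\nu^2$ from $F_1$. These subtractions change neither the commutator nor the principal symbol of $A_3$, and they make $A_1=A_2=0$. The equation for $m=4$ becomes $[A_3,L]=0$, contradicting Lemma 2(b).

Let $n>2$, and suppose there are lifts commuting modulo $\nu^5$. By the Poincaré lemma in $x_3,\dots,x_n$, three successive inner automorphisms arrange $F_j\equiv\xi_j\bmod\nu^4$ for $j\ge3$. Then $F_1,F_2$ are independent of $x_3,\dots,x_n$ modulo $\nu^4$. Discard the terms divisible by $\nu^4$ and set $\xi_3=\dots=\xi_n=0$. This contradicts the case $n=2$. ∎

## 3. Normal forms along a fibre

We turn to Theorem B. The obstructions to gluing local quantizations will lie in $H^2(M,\mathcal C)$, where $\mathcal C$ is the sheaf of smooth real *first integrals*, the functions Poisson commuting with $f$. Such classes can be tested on one fibre at a time. This section constructs charts along a fibre that will make the gluing there canonical.

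### 3.1 Eliasson charts

There are four kinds of blocks.

| block | actions | angles |
|---|---|---|
| regular | $\xi$ | $x$ |
| elliptic | $(x^2+\xi^2)/2$ | $\arg(\xi+ix)$ |
| hyperbolic | $x\xi$ | $\log\lvert x\rvert$ or $-\log\lvert\xi\rvert$ |
| focus-focus ($x,\xi\in\mathbb R^2$) | $(x\cdot\xi,\ x_1\xi_2-x_2\xi_1)$ | $(\log\lvert x\rvert,\arg x)$ or $(-\log\lvert\xi\rvert,\arg\xi)$ |

A *chart centred at $m$* is a Darboux chart sending $m$ to the origin of a product of blocks, whose actions $q=(q_1,\dots,q_n)$ satisfy $df=A\,dq$ with $A$ a smooth invertible matrix. Thus $\{f_i,q_j\}=0$. We shrink charts freely.

**We call $f$ non-degenerate if every point is the centre of a chart.** Eliasson's theorem asserts that this follows from the usual Cartan subalgebra condition [El, MZ]. See [SV, Remark 4.16] for the history of its proof. We use only the existence of the charts.

Call the elliptic actions and the actions $x_1\xi_2-x_2\xi_1$ *periodic*. Call $x\xi$ and $x\cdot\xi$ *unstable*. For a periodic or unstable action $q_j$, let $Z_j$ be the set where the coordinates of its block vanish, and let $r_j$ be the norm of the actions of that block. We say that $q_j$ is *singular at $p$* if $p\in Z_j$.

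Actions that are not singular at $p$ have angles $\theta_j$ near $p$, given by the table, with $\{q_i,\theta_j\}=\delta_{ij}$. Using $(\theta_j-\theta_j(p),\,q_j-q_j(p))$ as coordinates in those blocks gives the *recentred chart* at $p$.

A *sector* is the closed subset of a chart obtained by imposing $x\ge0$ or $x\le0$ in each hyperbolic block. We use three facts about a first integral $a$ near the centre.

**(C1)** On each sector, $a$ is a smooth function of $q$.

**(C2)** We have $da=\sum_j(\partial_ja)\,dq_j$ with $\partial_ja\in\mathcal C$.

**(C3)** Suppose $q_j$ is unstable and $a$ is flat along $Z_j$. Then $a$ and all its derivatives, including the iterated $\partial_ka$, are $O(r_j^N)$ for every $N$. In particular $a\log|x|$ is smooth, where $x$ is the position variable of that block.

The first two are proved in [VN, §2.3]; regular blocks only contribute parameters. For (C3), write $a=\varphi(q)$ on a sector. Each value of $q$ is attained at distance $\sqrt{2r_j}$ from $Z_j$, so $\varphi$ is flat on $\{r_j=0\}$. The last assertion follows from $r_j=O(|x|)$.

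Since $A$ is invertible, $a$ is also a smooth function of $f$ on each sector, and $\partial a/\partial f_i\in\mathcal C$. The fibre through the centre is $\{q=0\}$, and first integrals are locally constant on fibres.

**Lemma 3.** *Take two charts centred at $m$. Up to order and signs, their singular actions correspond, with $Z_j'=Z_j$. The difference $q_j'-q_j$ is zero for periodic actions, and is flat along $Z_j$ for unstable actions.*

*Proof.* By (C2), the Hessians of the singular actions of the two charts are Williamson bases of the same Cartan subalgebra, acting on the symplectic space transverse to the orbit of $m$. The weights of this action determine such a basis up to order and signs. We may therefore assume that
$$Y:=X_{q_j'}-X_{q_j}=\sum_kc_kX_{q_k},\qquad c_k\in\mathcal C,\quad c_k(m)=0.$$
The component of $X_{q_j'}$ in the block of $q_j$ vanishes only on $Z_j$. So $Z_j'\subset Z_j$, and they agree by dimension.

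At $p\in Z_j$, the fields $X_{q_j}$ and $X_{q_j'}$ vanish and commute. They act diagonalizably on every space of complex finite jets at $p$, with eigenvalues in $\mathbb Z[i]$. The same is therefore true of $Y$. The eigenvalues of the linear part of $Y$ are continuous in $p$ and vanish at $m$, so they vanish along $Z_j$. Hence $Y$ acts as zero on all jets, and $q_j'-q_j$ is flat along $Z_j$.

In the periodic case, $Y$ generates a circle action with trivial linear part at $m$. Thus $Y=0$ by Bochner's linearization theorem. ∎

### 3.2 Removing the flat ambiguity

**Proposition 4.** *Let $\Lambda$ be a compact subset of a fibre. It can be covered by finitely many charts $U_\alpha$, centred on $\Lambda$, with the following property. At every $m\in\Lambda\cap U_\alpha\cap U_\beta$, the germs of the actions singular at $m$ agree in the two charts, up to order and signs.*

*Proof.* **Step 1: labels.** The sign of each hyperbolic or focus-focus action can be changed by a linear symplectic map of its block. Choose the signs so that the covector $\partial q_j/\partial f$ has positive first nonzero entry on $\Lambda$.

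The *label* of an unstable action singular at $m\in\Lambda$ is this covector, together with the type of its block. By Lemma 3 it does not depend on the chart. Different actions of one chart have different labels.

Let $K_\ell\subset\Lambda$ be the set of points having a singular action with label $\ell$. In a chart centred on $\Lambda$, this set is either empty or equal to $\Lambda\cap Z_j$ for one $j$. So $K_\ell$ is compact, and only finitely many labels occur.

**Step 2: one action for each label.** We construct a first integral $p_\ell$ near $K_\ell$ that differs from each local action $q_j$ with label $\ell$ by a function flat along $Z_j$. The method is Whitney's extension construction, carried out on connected components of preimages of cubes.

Cover $K_\ell$ by the interiors of finitely many compact sets $U'_\alpha$, each inside a chart centred on $K_\ell$. Let $q^\alpha$ be the vector of the one or two actions of the relevant block. Let $N\subset\bigcup U'_\alpha$ be an open neighbourhood of $K_\ell$.

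A *piece* is the intersection of some $N\cap U'_\alpha$ with a sector. The pieces form a finite closed cover of $N$. On a piece $S$ we have $q^\alpha=\varphi_S\circ f$, with $\varphi_S$ smooth and compactly supported.

Let $r(p)$ be the least of the numbers $|\varphi_S(f(p))|$ for $S\ni p$. By Lemma 3, (C3) and compactness, we can take $N$ so small that these numbers are all at most $2r(p)$, and
$$|\partial^\gamma(\varphi_S-\varphi_{S'})(f(p))|\le C_{\gamma,k}\,r(p)^k\qquad(p\in S\cap S') \tag{1}$$
for all $\gamma$ and $k$.

Let $B\subset\mathbb R^n$ be a dyadic cube of side $\varepsilon$, let $B^*$ be its open concentric double, and let $\Gamma$ be a connected component of $N\cap f^{-1}(B^*)$. Any two pieces meeting $\Gamma$ are joined by a chain of distinct pieces in which consecutive ones intersect inside $\Gamma$. The $\varphi_S$ are Lipschitz, so there is a uniform constant $C$ with
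$$r(p')\le C(r(p)+\varepsilon)\qquad(p,p'\in\Gamma).$$

Call $(B,\Gamma)$ *good* if $2C\varepsilon\le r(p)\le4C\varepsilon$ for some $p\in\Gamma$. Then $r$ is comparable to $\varepsilon$ throughout $\Gamma$. Apply (1) and Taylor's formula along the chains. For any two pieces meeting a good $\Gamma$, we get uniformly
$$\partial^\gamma(\varphi_S-\varphi_{S'})=O(\varepsilon^k)\quad\text{on }B^*,\quad\text{for all }\gamma,k. \tag{2}$$

Let $\chi_B\ge0$ be a translate and dilate of a fixed bump function, equal to $1$ on $B$ and compactly supported in $B^*$. Then $\chi_{B,\Gamma}=1_\Gamma\cdot(\chi_B\circ f)$ is a smooth first integral on $N$. For each good pair choose a piece $S(B,\Gamma)$ meeting $\Gamma$. On $\{r>0\}$ put
$$\tilde q=\frac{\sum_{\rm good}\chi_{B,\Gamma}\cdot(\varphi_{S(B,\Gamma)}\circ f)}{\sum_{\rm good}\chi_{B,\Gamma}} .$$
The sums are locally finite with bounded overlap, and the denominator is at least $1$. Derivatives of order $k$ of the cutoffs are $O(r^{-k})$. By (2), all derivatives of $\tilde q-q^\alpha$ are $O(r^k)$ for every $k$.

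So $\tilde q$ extends to a smooth first integral on $N$, and $\tilde q-q^\alpha$ is flat on $\{r=0\}$. Let $p_\ell$ be the unstable component of $\tilde q$.

**Step 3: adapting the charts.** Take a chart centred at $m\in\Lambda$. Put $b_j=p_\ell-q_j$ if $q_j$ is unstable with label $\ell$, and $b_j=0$ otherwise. We apply Moser's method to $q^t=q+tb$; compare [VN2].

Near $m$, for $0\le t\le1$, the equations
$$\beta_j+t\sum_k\beta_k\,\partial_kb_j=b_j$$
determine first integrals $\beta_j$. They are flat along $Z_j$ for unstable $q_j$, and zero otherwise. Put $\theta_j=\log|x|$ in the block of each unstable $q_j$. By (C3), $H_t=\sum_j\beta_j\theta_j$ is smooth and flat at $m$. Moreover $\{H_t,q^t\}=-b$.

The flow $\phi_t$ of $H_t$ fixes $m$ and satisfies $q^t\circ\phi_t=q$. Composing the chart with $\phi_1^{-1}$ gives a chart whose unstable actions are the $p_\ell$. Finitely many such charts cover $\Lambda$, and their periodic singular actions agree by Lemma 3. ∎

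We also need that **$\omega$ is exact near $\Lambda$**. In a chart centred on the fibre, the fibre is a finite union of isotropic linear subspaces. So the radial primitive $\lambda_\alpha$ of $\omega$ vanishes along every smooth curve in the fibre. Consequently $\lambda_\alpha-\lambda_\beta$ has a unique germ of primitive, along the fibre, that vanishes on the fibre. These primitives form a Čech cocycle. A partition of unity then corrects the $\lambda_\alpha$ by exact forms so that they glue.

## 4. Local quantizations

Equivalences carry quantizations to quantizations, so we assume that $\star$ is even. Let $\mathcal L$ be the sheaf $C^\infty_{\mathbb R}[[\nu^2]]$. From now on write
$$[a,b]=\nu^{-1}(a\star b-b\star a),\qquad a\bullet b=\tfrac12(a\star b+b\star a).$$
Both operations preserve $\mathcal L$. The sheaf of groups $\mathcal G=\exp(\nu^2\mathcal L)$, with the Campbell–Hausdorff product, acts by automorphisms of $\star$. All quantizations below have components in $\mathcal L$.

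### 4.1 Functional calculus

Let $F$ be a local quantization. For $a\in\mathcal C$ put
$$\rho_F(a)(p)=\sum_\gamma\frac1{\gamma!}\,\frac{\partial^\gamma a}{\partial f^\gamma}(p)\;\big((F-f(p))^{\star\gamma}\big)(p).$$
Only finitely many terms contribute at each order in $\nu$, and their coefficients are smooth in $p$. On polynomials in $f$, this is substitution of $F$.

At a regular point, any first integral agrees to any given finite order with a polynomial in $f$. So identities valid for polynomials extend to $\mathcal C$, first at regular points and then everywhere by continuity. This gives the following properties.

- The map $\rho_F$ is an algebra homomorphism, compatible with equivalences.
- It is determined by the elements $Q_j=\rho_F(q_j)$, through the same formula with $(q,Q)$ in place of $(f,F)$. Any commuting lifts $Q_j$ of the $q_j$ arise in this way.
- Let $D$ be a derivation given by differential operators, possibly including $\nu\partial_\nu$. If each $DQ_j$ commutes with all the $Q_k$, then $D\rho_F(a)=\sum_j\rho_F(\partial_ja)\star DQ_j$.

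By induction on the order in $\nu$, the centralizer of $F$ in $\mathcal L$ is $\rho_F(\mathcal C[[\nu^2]])$. Thus
$$c\longmapsto\exp\rho_F(c) \tag{3}$$
identifies the additive sheaf $\nu^2\mathcal C[[\nu^2]]$ with the stabilizer of $F$ in $\mathcal G$. This identification is compatible with conjugation.

### 4.2 Euler derivations

We use three standard facts [De, GR, Ne].

1. On a contractible Darboux chart there is an equivalence $T$ from the Moyal product to $\star$.
2. On such a chart, every $\nu$-linear derivation has the form $[v,\cdot\,]$.
3. On an open set $W$ where $\omega$ is exact, $\star$ has a derivation $D=\nu\partial_\nu+E_0+O(\nu)$, where the vector field $E_0$ satisfies $L_{E_0}\omega=\omega$.

The obstruction to the third is Deligne's class $\nu^2\partial_\nu c(\star)$, which equals $-[\omega]$ because $\star$ has trivial class.

We take $T$ and $D$ real and even in $\nu$. For $D$ this is achieved by averaging. For $T$, replace a real equivalence by $T(T^{-1}T^\sigma)^{1/2}$, where $\sigma$ changes the sign of $\nu$. The use of Euler derivations to rigidify a gluing goes back to De Wilde and Lecomte; see [De].

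Fix $W$ and $D$. Then $\delta=D-1$ is a derivation of the Lie algebra $\mathcal L$. Form the sheaves of Lie algebras
$$\hat{\mathfrak g}=\mathcal L\rtimes\mathbb R\delta,\qquad \mathfrak g=\hat{\mathfrak g}/\nu^2\mathcal L=C^\infty\rtimes\mathbb R\delta .$$
The group $\mathcal G$ acts on $\hat{\mathfrak g}$.

Take a chart $\kappa$ in $W$, in the sense of §3, and an equivalence $T$ on it. Let $E=\frac12\sum(x\partial_x+\xi\partial_\xi)$. Then $Eq_j=d_jq_j$, where $d_j=\frac12$ in regular blocks and $d_j=1$ otherwise.

The operator $D_\kappa=T(\nu\partial_\nu+E)T^{-1}$ is a derivation of $\star$, so $D_\kappa=D+[v,\cdot\,]$ for some $v\in\mathcal L$. Put $\hat e=\delta+v$, and let $e\in\mathfrak g$ be its reduction. Then $[e,a]=(E-1)a$ for every function $a$.

The actions have degree at most two, so they commute for the Moyal product. Hence the $Q_j=Tq_j$ determine a local quantization $F_{\kappa,T}$. Call a quantization *standard* if it is locally of this form. The action of $\mathcal G$ preserves standard quantizations.

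### 4.3 Quantizing the symmetries of a chart

For a chart $\kappa$ centred at $m$, define the Lie algebra
$$\mathfrak e(\kappa)=\{t\in\mathfrak g_m:\ [t,\mathcal C_m]\subset\mathcal C_m,\ \ [t,q_j]=0\text{ for all }q_j\text{ singular at }m\}.$$
It depends only on the singular actions, up to order and signs. Explicitly,
$$\mathfrak e(\kappa)=\mathbb Re\ \oplus\ \mathcal C_m\ \oplus\bigoplus_{j\text{ regular}}\mathcal C_m\,x_j . \tag{4}$$
Indeed, if $b\in\mathfrak e(\kappa)$ is a function, then $b-\sum_{j\text{ regular}}\{q_j,b\}\,x_j$ commutes with $q$.

A *lift* of $\mathfrak e(\kappa)$ is a Lie algebra homomorphism $\rho:\mathfrak e(\kappa)\to\hat{\mathfrak g}_m$ such that:

- $\rho$ reduces to the inclusion modulo $\nu^2$;
- $\rho|_{\mathcal C_m}=\rho_F$, where $F=\rho(f)$;
- $\rho(ab)=\rho(a)\bullet\rho(b)$ for all $a\in\mathcal C_m$ and all functions $b\in\mathfrak e(\kappa)$.

The group $\mathcal G_m$ acts on the set of lifts.

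**Lemma 5.** *Any two lifts of $\mathfrak e(\kappa)$ are conjugate by a unique element of $\mathcal G_m$.*

*Proof.* For $s>0$, the operator $E+s$ is bijective on smooth functions on a ball about $m$. Its inverse sends $a$ to the function $p\mapsto\int_0^1t^{s-1}a(\sqrt t\,p)\,dt$.

The element $\exp(\nu^{2k}a)$ changes $\rho(e)$ by $-\nu^{2k}(E+2k-1)a$, plus terms of higher order. By induction on $k\ge1$, exactly one element of $\mathcal G_m$ carries $\rho(e)$ to $\rho'(e)$.

It remains to show that $\rho(e)=\rho'(e)$ implies $\rho=\rho'$. Let $y$ be an action or a regular coordinate $x_j$. Then $[e,y]=(d-1)y$ with $d\in\{\frac12,1\}$. If $\nu^{2k}a$ is the leading term of $\rho(y)-\rho'(y)$, then $(E+2k-d)a=0$, so $a=0$. Thus $\rho$ and $\rho'$ agree on all such $y$. By §4.1 and (4), they are equal. ∎

**Lemma 6.** *Let $m$ be any point in the domain of $(\kappa,T)$, and let $\kappa'$ be any chart centred at $m$. There is a lift $\rho$ of $\mathfrak e(\kappa')$ with $\rho(f)=F_{\kappa,T}$. If $\kappa$ and $\kappa'$ have the same singular actions at $m$, then $e\in\mathfrak e(\kappa')$, and $\rho$ can be chosen with $\rho(e)=\hat e$.*

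*Proof.* Choose angles $\theta_j$ for the actions of $\kappa$ that are not singular at $m$. For the unstable singular actions, put $\theta_j=\log|x|$ on the dense open set where this is defined. Periodic singular actions get no angle.

Write $t\in\mathfrak e(\kappa')$ as $se+b$, with $s\in\mathbb R$ and $b$ a function. Put $a_j=\{q_j,b\}\in\mathcal C_m$. If $q_j$ is singular at $m$, then
$$a_j=-[t,q_j]=-[t,\,q_j-q_j'],$$
with signs matched as in Lemma 3. By that lemma, $a_j$ is zero in the periodic case and flat along $Z_j$ in the unstable case. By (C3), $a_0=b-\sum_j a_j\theta_j$ is smooth, and it is a first integral.

With $F=F_{\kappa,T}$ and $\Theta_j=T\theta_j$, define
$$\rho(t)=s\hat e+\rho_F(a_0)+\sum_j\rho_F(a_j)\bullet\Theta_j. \tag{5}$$
All coefficients are smooth, again by (C3). It suffices to check the required identities where the $\theta_j$ are defined.

The Moyal bracket with a polynomial of degree at most two is the Poisson bracket. The two angles of a focus-focus block depend only on $x$ or only on $\xi$. Hence
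$$[Q_i,\Theta_j]=\delta_{ij},\qquad[\Theta_i,\Theta_j]=0,\qquad D_\kappa Q_j=d_jQ_j,\qquad D_\kappa\Theta_j=T(E\theta_j),$$
and $E\theta_j$ is either $\theta_j/2$ or a constant. The chain rule of §4.1 gives
$$[\rho_F(a),\Theta_j]=\rho_F(\partial_ja),\qquad D_\kappa\rho_F(a)=\rho_F(Ea).$$
The identities for $D_\kappa$ show that (5) respects brackets with $e$.

The other identities say that $\rho_F(a)$ and $\Theta_j$ obey the commutation relations of the operators $a$ and $-\nu\partial_j$. Under this correspondence, $\sum_j\rho_F(a_j)\bullet\Theta_j$ is
$$-\nu\sum_j\big(a_j\partial_j+\tfrac12(\partial_ja_j)\big).$$
This is $-\nu$ times the Lie derivative on half-densities along $\sum a_j\partial_j$. The Lie derivative on half-densities respects brackets and satisfies $L_{aV}=\frac12(aL_V+L_Va)$. These two facts give the remaining conditions on a lift. The last assertion of the lemma is immediate from (5). ∎

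Lemmas 5 and 6 show that **any two standard quantizations are locally conjugate under $\mathcal G$**.

## 5. Proof of Theorem B

### 5.1 The obstruction classes

Choose an open cover of $M$ with standard quantizations $F_\alpha$. After refining it, choose sections $u_{\alpha\beta}$ of $\mathcal G$ on the overlaps with $u_{\alpha\beta}F_\beta=F_\alpha$. By (3),
$$u_{\alpha\beta}u_{\beta\gamma}=\exp\big(\rho_{F_\alpha}(c_{\alpha\beta\gamma})\big)\,u_{\alpha\gamma},\qquad c_{\alpha\beta\gamma}\in\nu^2\mathcal C[[\nu^2]].$$
The stabilizers are abelian and (3) is compatible with conjugation. So $c$ is a Čech 2-cocycle, and other choices change it by a coboundary on a common refinement. Its coefficient of $\nu^{2k}$ defines a class
$$c_k\in H^2(M,\mathcal C),\qquad k\ge1.$$

### 5.2 The classes vanish on fibres

Let $\Lambda$ be a compact subset of a fibre, and let $W$ be a neighbourhood on which $\omega$ is exact. Take the charts $\kappa_\alpha$ of Proposition 4 inside $W$, and equivalences $T_\alpha$. They give $F_\alpha$, $E_\alpha$, $e_\alpha$ and $\hat e_\alpha$ as in §4.2.

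For $m\in\Lambda$, let $\mathfrak e_m$ be the algebra attached to any one of these charts, recentred at $m$. By Proposition 4 it does not depend on the choice.

**Claim.** *For $m\in\Lambda\cap U_\alpha$ there is exactly one lift $\rho_{\alpha,m}$ of $\mathfrak e_m$ with $\rho_{\alpha,m}(f)=F_\alpha$ and $\rho_{\alpha,m}(e_\alpha)=\hat e_\alpha$.*

Existence is Lemma 6. By Lemma 5 and (3), two such lifts differ by an element $\exp\rho_{F_\alpha}(c)$ that fixes $\hat e_\alpha$. If $\nu^{2k}a$ is the leading term of $c$, then $(E_\alpha+2k-1)a=0$.

On first integrals, $E_\alpha$ acts as $\sum_jd_jq_j\partial_j$. Since $m$ lies on the fibre through the centre of $\kappa_\alpha$, we have $q(m)=0$. Write $a=\varphi(q)$ on a sector of the recentred chart. Then
$$\varphi(t^{d_1}q_1,\dots,t^{d_n}q_n)=t^{1-2k}\varphi(q),\qquad0<t\le1 .$$
Letting $t\to0$ gives $\varphi=0$. This proves the claim.

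For $m\in\Lambda\cap U_\alpha\cap U_\beta$, let $u_{\alpha\beta}(m)\in\mathcal G_m$ be the unique element carrying $\rho_{\beta,m}$ to $\rho_{\alpha,m}$. Uniqueness gives
$$u_{\alpha\beta}(m)\,u_{\beta\gamma}(m)=u_{\alpha\gamma}(m).$$

We check that these germs form a section of $\mathcal G|_\Lambda$. By the claim, $u=u_{\alpha\beta}(m)$ is characterized by the finitely many equations
$$uF_\beta=F_\alpha,\qquad u\,\rho_{\beta,m}(e_\alpha)=\hat e_\alpha .$$
Formula (5) represents $\rho_{\beta,m}(e_\alpha)$ on a neighbourhood of $m$, using only the angles of actions that are not singular at $m$. The same angles can be used at nearby points $m'\in\Lambda$, so the same expression represents $\rho_{\beta,m'}(e_\alpha)$. Hence a representative of $u_{\alpha\beta}(m)$ has germ $u_{\alpha\beta}(m')$ at all these points.

Computing the restrictions of the $c_k$ to $\Lambda$ with these sections gives
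$$c_k|_\Lambda=0\qquad\text{for all }k .$$

### 5.3 The classes vanish globally

Suppose $f$ is proper. Smooth functions of $f$ act on $\mathcal C$ by multiplication. So the sheaves $R^pf_*\mathcal C$ are modules over $C^\infty_{\mathbb R^n}$, and are therefore acyclic. The Leray spectral sequence gives
$$H^2(M,\mathcal C)=\Gamma(\mathbb R^n,R^2f_*\mathcal C).$$
By proper base change, the stalk of $R^2f_*\mathcal C$ at $b$ is $H^2(f^{-1}(b),\mathcal C)$. Thus §5.2 implies $c_k=0$.

If $f$ is not proper, apply the same argument to $f|_K$, where $K$ is the compact closure of the given open set. It shows that $c_k|_K=0$ for all $k$. Now replace $M$ by that open set.

### 5.4 Gluing

Suppose that $u_{\alpha\beta}\equiv1\bmod\nu^{2k}$, which is true for $k=1$. Let $v_{\alpha\beta}$ be the coefficient of $\nu^{2k}$ in $\log u_{\alpha\beta}$. Its Čech coboundary represents $c_k=0$. After refining the cover, we can therefore multiply the $u_{\alpha\beta}$ by elements $\exp\rho_{F_\alpha}(\nu^{2k}b_{\alpha\beta})$, with $b_{\alpha\beta}\in\mathcal C$, so that $v$ becomes a cocycle.

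A partition of unity gives smooth functions $v_\alpha$ with $v_{\alpha\beta}=v_\alpha-v_\beta$. Replace $F_\alpha$ by $\exp(-\nu^{2k}v_\alpha)F_\alpha$, and adjust the $u_{\alpha\beta}$ accordingly. Now $u_{\alpha\beta}\equiv1\bmod\nu^{2k+2}$.

After this step, the commuting families $F_\alpha$ agree on overlaps modulo $\nu^{2k+2}$, and they have changed only by $O(\nu^{2k})$. Their global truncations therefore converge $\nu$-adically to a quantization $F\in\mathcal L(M)^n$. This proves Theorem B. ∎

## 6. Proof of Corollary C

The star product of the pseudodifferential calculus on $T^*Y$ has trivial class [BNPW]. So does the Berezin–Toeplitz star product with half-forms [Ch, Theorem 1.3]. Each is related to Fedosov's product by an equivalence compatible with taking adjoints [Ne, §5]. Theorem B and Borel summation give self-adjoint operators commuting modulo $O(\hbar^\infty)$. This proves (1).

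In case (2), $\hbar=1/k$, and we have Hermitian matrices $P_1,\dots,P_n$ of size $N=O(k^n)$. Their commutators have norm at most some $\varepsilon=O(k^{-\infty})$, with $\varepsilon>0$. We use a standard argument for almost commuting matrices; compare [PS].

Split the spectrum of $P_1$ at every gap longer than $\sqrt\varepsilon$. Each resulting cluster has diameter at most $N\sqrt\varepsilon$. On the spectral subspace of each cluster, replace $P_1$ by one of its eigenvalues there. In an eigenbasis of $P_1$, the entries of $P_j$ between different clusters have modulus at most $\sqrt\varepsilon$. Delete these entries.

Each matrix has changed by at most $N\sqrt\varepsilon=O(k^{-\infty})$, and $P_1$ now commutes exactly with the others. Repeat with $P_2$ inside each block, and so on. The resulting Hermitian matrices commute exactly. They differ from the original ones by $O(k^{-\infty})$, so they are Toeplitz operators with the same symbols. ∎

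## References

[BMMT] A. Bolsinov, V. Matveev, E. Miranda, S. Tabachnikov, *Open problems, questions and challenges in finite-dimensional integrable systems*, Phil. Trans. R. Soc. A 376 (2018). arXiv:1804.03737.

[BNPW] M. Bordemann, N. Neumaier, M. Pflaum, S. Waldmann, *On representations of star product algebras over cotangent spaces on Hermitian line bundles*, J. Funct. Anal. 199 (2003).

[Ch] L. Charles, *Symbolic calculus for Toeplitz operators with half-forms*, J. Symplectic Geom. 4 (2006). arXiv:math/0602167.

[CPV] L. Charles, Á. Pelayo, S. Vũ Ngọc, *Isospectrality for quantum toric integrable systems*, Ann. Sci. ÉNS 46 (2013).

[De] P. Deligne, *Déformations de l'algèbre des fonctions d'une variété symplectique: comparaison entre Fedosov et De Wilde, Lecomte*, Selecta Math. 1 (1995).

[El] L. H. Eliasson, *Hamiltonian systems with Poisson commuting integrals*, thesis, Stockholm, 1984.

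[Fe] B. Fedosov, *A simple geometrical construction of deformation quantization*, J. Differential Geom. 40 (1994).

[GR] S. Gutt, J. Rawnsley, *Equivalence of star products on a symplectic manifold: an introduction to Deligne's Čech cohomology classes*, J. Geom. Phys. 29 (1999).

[GvS] M. Garay, D. van Straten, *Classical and quantum integrability*, Mosc. Math. J. 10 (2010), 519–545. arXiv:0802.1647.

[MZ] E. Miranda, N. T. Zung, *Equivariant normal form for nondegenerate singular orbits of integrable Hamiltonian systems*, Ann. Sci. ÉNS 37 (2004).

[Ne] N. Neumaier, *Local ν-Euler derivations and Deligne's characteristic class of Fedosov star products and star products of special type*, Comm. Math. Phys. 230 (2002).

[PS] C. Pearcy, A. Shields, *Almost commuting matrices*, J. Funct. Anal. 33 (1979).

[RY] N. Reshetikhin, M. Yakimov, *Deformation quantization of Lagrangian fiber bundles*, Conférence Moshé Flato 1999, Vol. II, Kluwer, 2000.

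[ST] G. Sharygin, D. Talalaev, *Deformation quantization of integrable systems*, J. Noncommut. Geom. 11 (2017), 741–756.

[SV] D. Sepe, S. Vũ Ngọc, *Integrable systems, symmetries and quantization*, Lett. Math. Phys. 108 (2018).

[VN] S. Vũ Ngọc, *Formes normales semi-classiques des systèmes complètement intégrables au voisinage d'un point critique de l'application moment*, Asymptot. Anal. 24 (2000).

[VN2] S. Vũ Ngọc, *On semi-global invariants for focus-focus singularities*, Topology 42 (2003).
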